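\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sG}{\mathcal{G}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title[Ueno-type manifolds with arbitrary weights]{On the unirationality of Ueno-type manifolds with arbitrary weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

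\begin{document}

\begin{abstract}
We prove that the quotient of a power $E^n$ of a complex elliptic curve by an arbitrary automorphism of finite order is unirational if and only if it is rationally connected. The same holds for all products of elliptic curves, provided that one explicit fourfold does not occur as a factor, and also for abelian groups which fix the origin and have order not divisible by $6$. Moreover, we prove the unirationality of a class of twisted forms of the Ueno-type manifolds $X_{4,6}$ and $X_{5,6}$.
\end{abstract}

\maketitle

\section{Introduction}

The ground field is $\CC$, except in Theorem \ref{twisted}, and $\omega=e^{2\pi i/3}$. The harmonic and the equianharmonic elliptic curves
$$E(4):\ y^2=x^3+x,\qquad E(6):\ y^2=x^3+1$$
have automorphism groups $\mu_4$ and $\mu_6$. The Ueno-type manifold $X_{n,m}$ is a resolution of the quotient of $E(m)^n$ by the scalar action of $\mu_m$. As all our questions are birational, we do not distinguish between a quotient and its resolutions. Our purpose is to replace the scalar action by an arbitrary one.

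\begin{defin}
Let $g$ be an automorphism of finite order of an abelian variety, fixing the origin. It has {\bf type} $\frac1m(a_1,\dots,a_n)$, where $0<a_k<m$, if its eigenvalues different from $1$ on the tangent space are the numbers $e^{2\pi ia_k/m}$. Its {\bf age} is $\sum a_k/m$. We call $g$ {\bf small} if its age lies strictly between $0$ and $1$, and a {\bf reflection} if $n=1$.
\end{defin}

By the work of Ueno (\cite{Ue75}), $X_{n,m}$ has Kodaira dimension $0$ for $n\ge m$. Koll\'ar and Larsen (\cite{KL09}) showed that ages decide in general whether a finite quotient of an abelian variety is uniruled or rationally connected. For $3\le n<m$ one has the following results:
\begin{itemize}
\item $X_{3,6}$ is rational (Oguiso and Truong, \cite{OT15});
\item $X_{3,4}$ is unirational (Catanese, Oguiso and Truong, \cite{COT14}), and even rational (Colliot-Th\'el\`ene, \cite{CT15});
\item $X_{4,6}$ is unirational (Catanese, Oguiso and Verra, \cite{COV15}).
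\end{itemize}
The unirationality of $X_{5,6}$ was asked for in \cite{COV15} and again in \cite[Remark 1.3]{Og24}. Mellit (\cite{Me17}) deduced the rationality of $X_{4,6}$ and $X_{5,6}$ from conjectural curve counts.

Here is our main result.

\begin{theorem}\label{main}
Let $A$ be isogenous to a product of elliptic curves. Let $G$ be a finite abelian group of automorphisms of $A$ fixing the origin, which is either cyclic or of order not divisible by $6$. Assume that
\begin{itemize}
\item[$(*)$] $A$ has no $G$-stable abelian subvariety of dimension $4$ on which $G$ acts as the group generated by an automorphism of type $\frac1{12}(1,2,3,5)$.
\end{itemize}
Then the following are equivalent:
\begin{enumerate}
\item $A/G$ is unirational;
\item $A/G$ is rationally connected;
\item on each non-zero $G$-stable abelian subvariety, some element of $G$ acts as a small automorphism.
\end{enumerate}
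\end{theorem}

The fourfold in $(*)$ is isogenous to $E(4)^3\times E(6)$, and its automorphism has an eigenvalue of order $12$. Also, if the quotient by a cyclic group has no regular $1$-form, then a generator has a fixed point, which may be taken as the origin. So we obtain:

\begin{corollary}\label{cor}
Let $E$ be any elliptic curve and $h$ any automorphism of finite order of the variety $E^n$. Then $E^n/\langle h\rangle$ is unirational if and only if it is rationally connected. The same holds on any product $E_1\times\dots\times E_n$ if $h$ acts factor by factor, or if its order is not divisible by $12$.
\end{corollary}

Besides $X_{4,6}$ and $X_{5,6}$, the theorem covers for instance the fourfolds of types $\frac16(1,1,1,2)$ and $\frac1{12}(1,2,2,5)$. It also covers the sevenfold obtained by dividing $E(6)^4\times E(4)^3$ by the automorphism
$$(z_1,\dots,z_7)\mapsto(\omega z_2,\omega z_3,\omega z_4,-\omega z_1,iz_5,iz_6,iz_7)$$
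of order $24$. This sevenfold is fibred over $X_{3,4}$, and its generic fibre is a twisted form of $X_{4,6}$. Such forms need a separate argument, because a parametrization of $X_{4,6}$, even a birational one, need not descend to them. One large class of forms can be treated over any field.

\begin{theorem}\label{twisted}
Let $K$ be a field of characteristic $\neq2,3$, let $L$ be an \'etale $K$-algebra of degree $n\le5$, and let $b\in L^*$. Then the $K$-variety
$$Z_{L,b}=\{(x,y)\in L\times L\mid y^2-bx^3\in K^*\}$$
is unirational over $K$.
\end{theorem}

The quotient of $Z_{L,b}$ by the scaling $(x,y)\mapsto(\lambda^2x,\lambda^3y)$ is, birationally, a form of $X_{n,6}$. The theorem of \cite{COV15} is the case $L=K^4$, $b=1$.

We do not discuss rationality, and we could not answer the following questions.

\begin{question}\label{q1}
Is the quotient fourfold of type $\frac1{12}(1,2,3,5)$ unirational?
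\end{question}

\begin{question}\label{q2}
Does Theorem \ref{main} hold for all abelian groups?
\end{question}

The proof of Theorem \ref{main} has two steps. In the first one we dominate $A/G$ by a tower of fibrations, whose generic fibres are twisted forms of quotients taken from a short list. In the second one we parametrize these forms.

For $X_{5,6}$ we follow the idea of \cite{COV15}, where $X_{4,6}$ is fibred in diagonal cubic surfaces. Writing the elliptic curve as $z^3=F(s)$, with $F$ an arbitrary cubic polynomial, we get diagonal cubic threefolds. Most of the other cases are conic bundles with a rational multisection, as in \cite{COT14}. The three hardest ones come from writing $E(6)$ as $\eta^2=F(s)$, and letting $F$ move on a line or a conic in the quadric of equianharmonic quartics.

\section{Proof of Theorem (\ref{main})}

In this section we reduce the theorem to Proposition \ref{key} below. The eigenvalues of small automorphisms of abelian varieties were studied in \cite{KL09}. We begin by deriving the part of the classification that we need.

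\begin{lemma}\label{blocks}
Let $g$ be a small automorphism of an abelian variety isogenous to a product of elliptic curves. Then its type is a union of single fractions with denominator $2,3,4$ or $6$, and of at most one of the pairs
$$\tfrac18(1,3),\quad\tfrac18(1,5),\quad\tfrac1{12}(1,5),\quad\tfrac1{12}(1,7).$$
\end{lemma}

\begin{proof}
On the tangent space of an isotypic factor, the characteristic polynomial of $g$ has coefficients in $\QQ$ or in an imaginary quadratic field. Consider an irreducible factor over this field, whose roots $e^{2\pi ia/d}$ have order $d\ge2$. If $a$ runs through all of $(\ZZ/d)^*$, the factor contributes $\varphi(d)/2$ to the age, so $d=2$.

Otherwise $a$ runs through a coset of a subgroup of index $2$ not containing $-1$. The real parts of the roots then add up to $\mu(d)/2\le1/2$. The inequality $1-\cos2\pi x\le5x$, valid for $x\ge0$, gives $\varphi(d)/2-1/2<5$. Hence $\varphi(d)\le10$.

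For $d=5,10$ there is no such subgroup. For $d=11,16,20,22,24,30$, already the units below $d/2$ have sum at least $d$. For $d=7,9,14,15,18$, cosets with least sum are
$$\{1,2,4\},\quad\{1,4,7\},\quad\{1,9,11\},\quad\{1,2,4,8\},\quad\{1,7,13\},$$
and again the sum is at least $d$. There remain $d=3,4,6$ and the four pairs of the statement. Each pair has age at least $1/2$.
\end{proof}

\begin{lemma}\label{list}
Assume moreover that no power of $g$ of lower order is small. Then $g$ is a reflection, or it has one of the types
\begin{gather*}
\tfrac13(1,1),\quad\tfrac14(1,1),\quad\tfrac14(1,1,1),\quad\tfrac18(1,3),\quad\tfrac18(1,2,3),\\
\tfrac16(1,1,1),\quad\tfrac16(1,1,2),\quad\tfrac16(1,1,1,1),\quad\tfrac16(1,1,1,2),\quad\tfrac16(1,1,1,1,1),\\
\tfrac1{12}(1,2,5),\quad\tfrac1{12}(1,3,5),\quad\tfrac1{12}(1,2,2,5),\quad\tfrac1{12}(1,2,3,5).
\end{gather*}
\end{lemma}

\begin{proof}
Suppose that $g$ is not a reflection, and first that no pair occurs. In order at most $4$, the only small type missing from the list is $\frac14(1,2)$, whose square is a reflection. In order $6$ at least two numerators are odd, as $g^3$ is not a reflection. This leaves the five listed types together with $\frac16(1,1)$, $\frac16(1,3)$, $\frac16(1,1,3)$, for which $g^2$ is small. In order $12$, neither $g^4$ nor $g^6$ is a reflection. This forces the type $\frac1{12}(2,2,3,3)$, for which $g^8$ is small.

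If a pair occurs, the rest of the type has age less than $1/2$. It is therefore empty or one of $(\frac16)$, $(\frac14)$, $(\frac13)$, $(\frac16,\frac16)$, $(\frac16,\frac14)$. For a pair with denominator $8$, the power $g^8$ is small unless the rest is empty or $(\frac14)$. This leaves the two listed types and $\frac18(1,5)$, whose square is small. For the pair $\frac1{12}(1,7)$ the rest is empty, $(\frac14)$ or $(\frac16)$, and then $g^4$, $g^4$ or $g^2$ respectively is small. For the pair $\frac1{12}(1,5)$, the power $g^3$ is small if the rest is empty or $(\frac13)$. The other four cases are listed.
\end{proof}

\begin{lemma}\label{rigid}
Let $g$ act on $B$ without the eigenvalue $1$, with one of the fourteen types above, and let $H$ be a finite abelian group of automorphisms of $B$ containing $g$. Then $(B,H)$ is determined up to equivariant isogeny by the representation of $H$ on the tangent space. Moreover, the representation of $H$ on the $\zeta$-eigenspace of $g$ is defined over $\QQ(\zeta)$.
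\end{lemma}

\begin{proof}
If $T$ is the tangent space, then $H_1(B,\CC)=T\oplus\overline T$ determines the rational representation $H_1(B,\QQ)$. For our types, $g$ has no common eigenvalue on $T$ and $\overline T$. So the eigenspaces of $g$ in $T$ are full eigenspaces in $H_1(B,\CC)$, and they determine the Hodge decomposition.
\end{proof}

We write $X(a_1,\dots,a_n;m)$ for $B/\langle g\rangle$. Equivariantly isogenous abelian varieties dominate one another equivariantly, so the choice of $B$ will not matter.

\begin{defin}
A variety with an action of a finite group $H$ is {\bf $H$-unirational} if it receives a dominant $H$-equivariant rational map from a linear representation of $H$.
\end{defin}

Such actions are called very versal in \cite{DR15}. The following statements will be proved in Sections \ref{cubics}--\ref{quartics}.

\begin{proposition}\label{key}
The following varieties are $H$-unirational:
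\begin{enumerate}
\item[(a)] $E(6)^2/\mu_3$, for $H=\mu_6\wr S_2$;
\item[(b)] $E(4)^3/\mu_4$ for $H=\mu_4\wr S_3$, and $E(6)^3/\mu_6$ for $H=\mu_3\wr S_3$;
\item[(c)] $X(1,2,3;8)$, for $H=\mu_4$ acting on the elliptic factor of type $\frac18(2)$;
\item[(d)] $X(1,1,2;6)$, for $H$ generated by $(z_1,z_2,z_3)\mapsto(z_2,-z_1,z_3)$ and $-1$;
\item[(e)] $E(6)^4/\mu_6$, for $H$ generated by $(z_1,z_2,z_3,z_4)\mapsto(z_2,z_3,z_4,-z_1)$;
\item[(f)] $X_{5,6}$, $X(1,3,5;12)$, $X(1,1,1,2;6)$ and $X(1,2,2,5;12)$, for $H=1$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{forms}
In the situation of Lemma \ref{rigid}, assume that $|H|=2^a3^b$, that $H$ is cyclic or of prime power order, and that the type of $g$ is not $\frac1{12}(1,2,3,5)$. Then $B/\langle g\rangle$ is $H$-unirational.
\end{lemma}

\begin{proof}
Write $H=H_2\times H_3$ as the product of its Sylow subgroups. A factor contained in $\langle g\rangle$ acts trivially on the quotient and may be ignored. We use Lemma \ref{rigid} throughout, and distinguish cases according to the order of $g$.

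{\it Order $3$.} Over $\QQ(\omega)$, the irreducible constituents of the tangent representation are $\QQ(\omega)$ or $\QQ(\omega,i)$, on which $H$ acts by roots of unity. Taking the basis $1,i$ in the second case, we get $H\subset\mu_6\wr S_2$. So (a) applies.

{\it Order $4$.} Let $n=\dim B\le3$. If $H_3=1$, the constituents are $\QQ(i)$ or $\QQ(\sqrt i)$, and we get in the same way $H\subset\mu_4\wr S_n$. Now use (b), forgetting a coordinate if $n=2$. If $H_3\ne1$, the constituents are $\QQ(i,\omega)$ and possibly $\QQ(i)$. As $H$ is cyclic, $H_2=\langle g\rangle$. The group $H_3$ acts by cyclic permutations on $E(4)^3$ or on its quotient by the diagonal, and (b) applies again.

{\it Order $6$.} Here $H$ is cyclic. If $|H_2|=2^{k+1}$ and $|H_3|=3^{l+1}$, then $H$ contains a $2^k$-th root of $g^3$ and a $3^l$-th root of $g^2$. The polynomials $x^{2^k}+1$ and $x^{3^l}-\omega^{\pm1}$ are irreducible over $\QQ(\omega)$. So $2^k$ divides the multiplicity of the eigenvalue $e^{2\pi i/6}$, and $3^l$ divides the multiplicity of every eigenvalue of $g$.

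For $\frac16(1,1,1,2)$ and $\frac16(1,1,1,1,1)$ we get $H=\langle g\rangle$, and (f) applies. For $\frac16(1,1,1)$ we get $k=0$ and $H_3\subset\mu_3\wr S_3$, and (b) applies. For $\frac16(1,1,2)$ we get $l=0$, and $H_2$ is generated by $g^3$ or by an element with eigenvalues $i,-i,\pm1$, so (d) applies. For $\frac16(1,1,1,1)$ we get $l=0$ and $k\le2$, and $H_2$ is conjugate to a subgroup of the group in (e).

{\it Order $8$.} The eigenspaces of $g$ are lines, so $H\subset\langle g\rangle\times\mu_4$ for $\frac18(1,2,3)$ and $H=\langle g\rangle$ for $\frac18(1,3)$. Use (c), and the projection onto $X(1,3;8)$.

{\it Order $12$.} Here $H$ is cyclic, and it acts through $\mu_{12}$ on the eigenline of $e^{2\pi i/12}$. This action is faithful, because the subgroups of prime order lie in $\langle g\rangle$. Hence $H=\langle g\rangle$. Use (f), and the projection of $X(1,2,2,5;12)$ onto $X(1,2,5;12)$.
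\end{proof}

\begin{lemma}\label{tower}
Let a finite abelian group $G$ act on varieties $B$ and $A'$, and let $g\in G$ act trivially on $A'$. If $A'/G$ is unirational and $B/\langle g\rangle$ is $G$-unirational, then $(B\times A')/G$ is unirational.
\end{lemma}

\begin{proof}
The variety $(B\times A')/G=(B/\langle g\rangle\times A')/G$ is dominated by $(V\times A')/G$ for some representation $V$. We show that the latter is rational over $A'/G$.

As $V$ is a sum of characters, it is enough to consider a field $L$ with a $G$-action and one variable $v$ on which $G$ acts by a character. Let $N$ be the kernel of the action on $L$. Then $L(v)^N=L(v^e)$ for some $e$. By Hilbert's Theorem 90 there is $c\in L^*$ such that $cv^e$ is invariant. Then $L(v)^G=L^G(cv^e)$.
\end{proof}

We can now prove Theorem \ref{main}. Clearly (1) implies (2).

Assume (2), and let $B\ne0$ be a stable abelian subvariety. By Poincar\'e reducibility $A/G$ dominates $B/G$, which is therefore rationally connected. If no element were small on $B$, the image of $G$ would act freely in codimension one, and $B/G$ would have canonical singularities by the Reid--Tai criterion (see \cite{KL09}). Its canonical class being torsion, its Kodaira dimension would be $0$. So (3) holds.

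Assume (3), and let $G_0$ be the product of the Sylow $2$- and $3$-subgroups of $G$. Choose a small element $g_1$ of least order. Put $B_1=(1-g_1)A$, and repeat the construction on the identity component of $\ker(1-g_1)$, using the image of $G$. We obtain an equivariant isogeny $B_1\times\dots\times B_r\to A$ and elements $g_k\in G$ such that:
\begin{itemize}
\item $g_k$ acts trivially on $B_l$ for $l>k$;
\item $g_k$ acts on $B_k$ without the eigenvalue $1$, and as in Lemma \ref{list}.
\end{itemize}
The order of $g_k$ on $B_k$ divides $24$, so we may take $g_k\in G_0$.

Suppose that $g_k$ has type $\frac1{12}(1,2,3,5)$ on $B_k$. Then $G$ is cyclic, and it acts on the four eigenlines through $\mu_{12}$. So its image is generated by $g_k$, which $(*)$ excludes.

Hence each $B_k/\langle g_k\rangle$ is $G_0$-unirational. This is Lemma \ref{forms} if $\dim B_k>1$. If $\dim B_k=1$, the quotient is $\PP^1$ with an action of a cyclic group, which is linear in a suitable affine coordinate. By Lemma \ref{tower} and descending induction on $k$, the variety $(B_k\times\dots\times B_r)/G_0$ is unirational. For $k=1$ it dominates $A/G$. \qed

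\section{Diagonal cubics and their unirationality}\label{cubics}

As in \cite{COV15}, we rely on the following result.

\begin{theorem}[Segre, Koll\'ar {\cite[Theorem 1]{Ko02}}]\label{SK}
A smooth cubic hypersurface of dimension at least $2$ over a field $K$ is unirational over $K$ if it has a $K$-point.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{twisted}]
Replacing $L$ by $L\times K^{5-n}$ and then projecting, we may assume $n=5$.

Let $F(s)$ be a cubic polynomial, with discriminant $\Delta$, Hessian $\sH$ and cubic covariant $\sG$. They satisfy the classical syzygy $4\sH^3=\sG^2+27\Delta F^2$ (see \cite{Cr99}). Let $Y$ be the $K$-variety of triples $(F,s,z)$, where $F$ has coefficients in $K$, and $s,z\in L$ satisfy $bz^3=F(s)$. On $Y$ the elements
$$x=\frac{4\sH(s)}{bz^2},\qquad y=\frac{4\sG(s)}{F(s)}$$
satisfy $y^2-bx^3=-432\Delta$. So they define a rational map to $Z_{L,b}$.

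Over $\overline K$, and for fixed general $F$, this map is a product of five maps of curves. These are non-constant: for $F=s^3+1$ one has $y=108(s^3-1)/(s^3+1)$. Since $\Delta$ is non-constant too, the map is dominant.

The fibre of $Y$ over a general $s$ consists of the $z$ such that $bz^3$ lies in the hyperplane of $L$ spanned by $1,s,s^2,s^3$. Over $\overline K$ its equation is
$$\sum_{k=1}^5\frac{b_k\,z_k^3}{\prod_{l\ne k}(s_k-s_l)}=0.$$
So it is the cone over a smooth cubic threefold. Make the dominant base change $s=bw^3$, with $w\in L$. Over the purely transcendental extension of $K$ generated by the coordinates of $w$, the threefold has the point $z=w$. We conclude by Theorem \ref{SK}.
\end{proof}

In particular $X_{5,6}$ is unirational. For the other cases we use an equivariant form of the same base change argument.

\begin{lemma}\label{multi}
Let $\pi:Y\dashrightarrow S$ and $\sigma:V\dashrightarrow Y$ be $H$-equivariant maps of irreducible varieties, where $V$ is a linear representation and $\pi\circ\sigma$ is defined and dominant. Assume one of the following.
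\begin{enumerate}
\item[(i)] The components of the general fibre of $\pi$ are rational curves, and $Y$ is smooth at the general point of $\sigma(V)$.
\item[(ii)] $Y\subset S\times W$ for a linear representation $W$, the general fibre is the cone over a smooth plane conic or over a smooth cubic hypersurface of dimension at least $2$, and the general point of $\sigma(V)$ is not a vertex.
\end{enumerate}
Then $Y$ is $H$-unirational.
\end{lemma}

\begin{proof}
Adding a summand to $V$, we may assume that it is faithful. The generic fibre of $Y\times_SV\to V$ descends to $K=\CC(V)^H$, and $\sigma$ gives it a $K$-point.

In case (i) this point is smooth, because the differential of $\pi\circ\sigma$ is generically surjective. The component through it is then a $K$-rational curve. In case (ii), Hilbert's Theorem 90 shows that we have the cone over a conic or a cubic defined over $K$ and having a $K$-point. It is $K$-unirational, by Theorem \ref{SK} in the case of a cubic.

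Thus we get an equivariant map $V\times\AAA^r\dashrightarrow Y$, with trivial action on $\AAA^r$. Its image has the dimension of $Y$.
\end{proof}

We also need equations for our quotients. Consider the following weighted homogeneous families of curves, with parameter $t\in\CC^*$. The last column lists the negatives of the weights of the regular $1$-forms when $t$ has weight $1$.
$$\renewcommand{\arraystretch}{1.25}
\begin{array}{l|l|l}
\text{curve}&\text{$1$-forms}&\text{type}\\\hline
y^2=x^3+t&dx/y&\frac16(1)\\
y^2=x^3+tx&dx/y&\frac14(1)\\
p(p^2+w^2)=t&dp/(pw)&\frac13(1)\\
y^2=x^5+tx&x\,dx/y,\ dx/y&\frac18(1,3)\\
y^2=x^7+tx&x^2dx/y,\ x\,dx/y,\ dx/y&\frac1{12}(1,3,5)
\end{array}$$
The base point is the point at infinity; for the third curve, it is the one in the direction $p=0$.

Let $B_t$ be a product of Jacobians of such curves, with the same $t$, and let $m$ be the least common denominator. Then $\CC^*$ acts on the total space $\widehat B$ of the family $(B_t)$, with weight $m$ on $t$. We have $\widehat B/\CC^*=B_1/\mu_m$, and a generator of $\mu_m$ has as type the union of the types in the table. So it is enough to parametrize $\widehat B$. Multiplying $t$ by a non-zero constant in one factor makes no difference.

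\begin{proof}[Proof of Proposition \ref{key} (a)]
Here $\widehat B$ is birational to the cone over the smooth cubic surface
$$p_1(p_1^2+w_1^2)=p_2(p_2^2+w_2^2).$$
The group $\mu_6\wr S_2$ acts linearly, by $(p_k,w_k)\mapsto(\omega p_k,-\omega w_k)$ and by exchanging the indices. It preserves the plane $V=\{p_1=p_2=0\}$, which lies in the cone. Apply Lemma \ref{multi} (ii), with $S$ a point.
\end{proof}

\section{Conic bundles in dimension three}\label{conics}

For linearly independent polynomials $f_1,f_2$, let $Y(f_1,f_2)$ be the variety
\begin{equation}\label{pencil}
\eta_k^2=\lambda f_1(s_k)+\tau f_2(s_k),\qquad k=1,2,3,
\end{equation}
taken over the open set of the $(s_1,s_2,s_3)$ for which the three vectors $(f_1(s_k),f_2(s_k))$ are pairwise independent. Eliminating $\lambda$ and $\tau$, we see that its fibres are cones over smooth conics. If $f_2=1$, there is the section $\eta=(1,1,1)$. If $f_2=s$, there is the multisection $s_k=z_k^2$, $\eta_k=z_k$. In both cases Lemma \ref{multi} (ii) applies.

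\begin{proof}[Proof of Proposition \ref{key} (b)]
For $d=3,4$, the group $\mu_d\wr S_3$ acts on $Y(s^d,1)$, by multiplying the $s_k$ by roots of unity and permuting the indices. The section is equivariant. The formulas
\begin{align*}
(x_k,y_k,t)&=(\lambda s_k,\ \lambda\eta_k,\ \lambda^2\tau)&&(d=3),\\
(x_k,y_k,t)&=(\lambda s_k^2,\ \lambda s_k\eta_k,\ \lambda\tau)&&(d=4)
\end{align*}
give dominant equivariant maps to $\{y_k^2=x_k^3+t\}$ and $\{y_k^2=x_k^3+tx_k\}$ respectively.
\end{proof}

\begin{lemma}
$X(1,3,5;12)$ is unirational.
\end{lemma}

\begin{proof}
The formula $(x_k,y_k,t)=(\lambda s_k,\lambda^3\eta_k,\lambda^5\tau)$ maps $Y(s^7,s)$ dominantly to the variety of triples of points on the curves $y^2=x^7+tx$. These have genus $3$, so the sum of the three points is a general point of the Jacobian.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key} (c)]
A general effective divisor of degree $2$ on $y^2=x^5+tx$ is given by $x^2+ux+a=0$, $y=x(vx+r)$, where
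$$(x^2+ux+a)(x^2+wx+b)+x(vx+r)^2=x^4+t.$$
Comparing coefficients, we find
$$u+w+v^2=0,\quad a+b+uw+2vr=0,\quad wa+ub+r^2=0,\quad t=ab.$$
The solutions with $u=w$ form a set of dimension $2$. So the threefold swept out by the Jacobians has birational coordinates $u,v,r$, and $a,b$ are quadratic polynomials in $r$ over $\CC(u,v)$.

Let $Y$ be given by $\eta^2=as^4+b$ in the space with coordinates $u,v,r,s,\eta$. The point $(as^2,as\eta)$ lies on $y^2=x^3+tx$. So $Y$ dominates $X(1,2,3;8)$, and $s\mapsto is$ induces the required action of $\mu_4$.

The fibres of $\pi=(u,v,s)$ are plane curves of degree $2$ in $r,\eta$. The formulas
\begin{gather*}
u=-z^2,\qquad w=z^2-v^2,\qquad r=z^2(z-v),\\
a=0,\qquad b=z^2(z-v)^2,\qquad\eta=z(z-v)
\end{gather*}
define an equivariant multisection with coordinates $z,v,s$. Since $\eta\neq0$ at its general point, Lemma \ref{multi} (i) applies.
\end{proof}

\section{Special geometry of equianharmonic quartics}\label{quartics}

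Let $\langle\,,\rangle$ be the standard bilinear form on $\CC^3$, and put
$$n(s)=(1-s^2,\ i(1+s^2),\ 2s),\qquad\text{so that }\langle n,n\rangle=0.$$
The map $T\mapsto F=\langle n,Tn\rangle$ is the classical isomorphism between traceless symmetric $3\times3$ matrices and quartics $F=as^4+bs^3+cs^2+ds+e$. It is compatible with $SO_3\cong PGL_2$. Hence $\tr T^2$ and $j:=\det T$ are non-zero constant multiples of the invariants
$$I=12ae-3bd+c^2,\qquad J=72ace+9bcd-27ad^2-27eb^2-2c^3.$$
Let $\sQ=\{I=0\}$. It is the cone over a smooth quadric threefold, and $T^3$ is the scalar $j$ on it. Quartics with a triple root lie in $\sQ$ and have $j=0$.

The next lemma is the classical syzygy of the quartic in the case $I=0$.

\begin{lemma}\label{syz}
Let $T\in\sQ$ with $j\ne0$, and let $r\ne0$. Put $\sH=\langle n,T^2n\rangle$ and $\sD=\det(n,Tn,T^2n)$. Then
$$(s,\eta)\mapsto(x,y)=(-r\sH/F,\ \eta^3\sD/F^3)$$
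is a non-constant map from the curve $\eta^2=rF(s)$ to the curve $y^2=x^3-jr^3$.
\end{lemma}

\begin{proof}
The Gram determinant of $n,Tn,T^2n$ is
$$\sD^2=\det\begin{pmatrix}0&F&\sH\\F&\sH&0\\\sH&0&jF\end{pmatrix}=-\sH^3-jF^3.$$
The ratio $\sH/F$ is non-constant, because $T$ has three distinct eigenvalues and so $T^2$ is not proportional to $T$.
\end{proof}

We first use the line in $\PP(\sQ)$ given by
\begin{equation}\label{line}
F=p(s^4+6s^2-3)+8ws,\qquad I=0,\qquad J=-1728\,p(p^2+w^2).
\end{equation}

\begin{lemma}\label{1112}
$X(1,1,1,2;6)$ is unirational.
\end{lemma}

\begin{proof}
For $F$ as in \eqref{line}, the variety $\{\eta_k^2=F(s_k),\ k=1,2,3\}$ is birational to $Y(s^4+6s^2-3,s)$, which is unirational. Put $t=p(p^2+w^2)$. Then $(p,w)$ is a point of the curve of type $\frac13(1)$. Lemma \ref{syz}, with $r=1$, gives three points on $y^2=x^3-j$, and $j$ is a constant multiple of $t$. For fixed $(p,w)$ the three points vary independently. So the map to $\widehat B$ is dominant.
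\end{proof}

\begin{proof}[Proof of Proposition \ref{key} (d)]
Use the same construction with $k=1,2$. Now $p$ and $w$ are rational functions of the free variables $s_1,\eta_1,s_2,\eta_2$.

The linear map $(s_1,\eta_1,s_2,\eta_2)\mapsto(s_2,\eta_2,s_1,-\eta_1)$ fixes $(p,w)$ and induces the first generator. The linear map $(s_k,\eta_k)\mapsto(-s_k,\eta_k)$ commutes with it and sends $(p,w)$ to $(p,-w)$. It conjugates $T$ by $\diag(1,1,-1)$, so it fixes $F(s_k)$ and $\sH(s_k)$ and changes the sign of $\sD(s_k)$. Hence it induces $-1$ on all three curves.
\end{proof}

Next we use conics in $\PP(\sQ)$.

\begin{proof}[Proof of Proposition \ref{key} (e)]
Let $Y$ be the quotient of
$$\{(F,s_1,\dots,s_4,\eta_1,\dots,\eta_4)\mid F\in\sQ,\ \eta_k^2=F(s_k)\neq0\}$$
by the scaling $(F,\eta)\mapsto(\lambda^2F,\lambda\eta)$. It is smooth and irreducible of dimension $7$. By Lemma \ref{syz} it dominates $E(6)^4/\mu_6$. The generator of $H$ lifts to the map $\gamma$ which fixes $F$ and sends $(s,\eta)$ to $(s_2,s_3,s_4,s_1,\eta_2,\eta_3,\eta_4,-\eta_1)$.

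{\it Step 1: the fibration.} Write
$$F=\sum_{k=0}^4F_k\,(s-s_1)^k(s-s_3)^{4-k},\qquad\xi=\frac{2i\sqrt3\,\eta_1\eta_3}{(s_1-s_3)^4}.$$
Then $\xi^2=-12F_0F_4$, and the equation $I=0$ becomes $F_2^2-\xi^2=3F_1F_3$. Put
$$\rho=\frac{F_2-\xi}{\sqrt3F_1}=\frac{\sqrt3F_3}{F_2+\xi},\qquad\rho'=\rho\circ\gamma.$$
The map $\gamma^2$ exchanges $F_k$ with $F_{4-k}$ and changes the sign of $\xi$. Hence $\rho\circ\gamma^2=1/\rho$, and $\pi=(s_1,\dots,s_4,\rho,\rho')$ is an equivariant map to $\AAA^4\times\PP^1\times\PP^1$.

{\it Step 2: the multisection.} Let $V$ have coordinates $\alpha,\beta,z_1,\dots,z_4$, where $H$ fixes $\alpha,\beta$ and acts on the $z_k$ as in the statement. Define an equivariant map $\sigma:V\dashrightarrow Y$ by
$$F=(s-\alpha)^3(s-\beta),\qquad\frac{s_k-\beta}{s_k-\alpha}=z_k^2,\qquad\eta_k=z_k(s_k-\alpha)^2.$$
Put $a_k=s_k-\alpha$. Up to the common factor $(s_1-s_3)^{-4}$ we have
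$$F_1=-a_1^3a_3(3z_1^2+z_3^2),\quad F_2=3a_1^2a_3^2(z_1^2+z_3^2),\quad\xi=2i\sqrt3\,a_1^2a_3^2z_1z_3.$$
Therefore, on $V$,
$$\rho=-\frac{a_3}{a_1}\cdot\frac{z_1-i\sqrt3\,z_3}{\sqrt3\,z_1-iz_3}.$$
Suppose that $\rho$ were algebraic over $L=\CC(s_1,\dots,s_4,\rho')$. The substitution $z_3\mapsto-z_3$ fixes $L$, and the ratio of $\rho$ to its transform is a non-constant function of $z_3/z_1$. So $z_3/z_1$ would be algebraic over $L$, and then successively $a_3/a_1$, $\alpha$ and $\beta$. This is absurd, as $L$ has transcendence degree at most $5$. The same holds with $\rho$ and $\rho'$ exchanged. Hence $\pi\circ\sigma$ is dominant.

{\it Step 3: the fibres.} On a general fibre of $\pi$, the quartic $F$ lies in the hyperplane
$$\Lambda_\rho:\quad2F_2=\sqrt3\,(\rho F_1+\rho^{-1}F_3)$$
and in the analogous hyperplane $\Lambda'_{\rho'}$ attached to $s_2,s_4$. On $\Lambda_\rho$, the equation of $\sQ$ is
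$$12F_0F_4+\tfrac34(\rho F_1-\rho^{-1}F_3)^2=0.$$
This is a quadric cone in $\PP^3$, on which each of the linear forms $F(s_1)$ and $F(s_3)$ cuts a double line.

The only points of $\PP(\sQ)$ common to all the $\Lambda'_{\rho'}$ are $(s-s_2)^4$ and $(s-s_4)^4$. Neither is the vertex of the cone, since $F(s_1)=0$ at the vertex. So, for general $\rho'$, the two hyperplanes cut a smooth conic $C$ on $\PP(\sQ)$. Each of $F(s_1),F(s_3)$ has a double zero on $C$, and by symmetry so has each of $F(s_2),F(s_4)$.

All ratios $F(s_k)/F(s_l)$ are therefore squares in $\CC(C)$, and every component of the fibre maps birationally to $C$. We conclude by Lemma \ref{multi} (i).
\end{proof}

The last case of Proposition \ref{key} uses the lines through a point of $\PP(\sQ)$.

\begin{lemma}\label{1225}
$X(1,2,2,5;12)$ is unirational.
\end{lemma}

\begin{proof}
{\it Step 1: three points on a harmonic curve.} Let $v=(1,0,0)$. For $T\in\sQ$ put
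\begin{gather*}
c_1=\langle v,Tv\rangle,\qquad c_2=\langle v,T^2v\rangle,\qquad D=\det(v,Tv,T^2v),\\
R=j-c_1c_2+\frac{2D}{i\sqrt3}.
\end{gather*}
Assume $j\ne0$, and choose $\theta$ with $\theta^3=j$. Then $T$ has an orthonormal eigenbasis, with eigenvalues $\theta_k=\omega^k\theta$. Let $M_k$ be the square of the $k$-th coordinate of $v$ in this basis. Then
$$M_k=\tfrac13\bigl(1+c_1\theta_k^{-1}+c_2\theta_k^{-2}\bigr).$$
From this and the Vandermonde determinant we get
$$\sum M_k=1,\qquad\sum_{k<l}M_kM_l=\frac{j-c_1c_2}{3j},\qquad M_1M_2M_3=\nu^2,$$
where $\nu=D/(3i\sqrt3\,j)$. Consequently
$$\prod_k(x-M_k)=x^3+\frac R{3j}\,x-(x+\nu)^2.$$
So the $(M_k,M_k+\nu)$ are three collinear points of the curve $y^2=x^3+\frac R{3j}x$. Conjugating $T$ by $SO_3$, we see that the triples $(M_k)$ are dense in the plane $\sum M_k=1$. In particular $R\not\equiv0$, because $R=0$ implies $(\sum_{k<l} M_kM_l)^2=4M_1M_2M_3$.

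{\it Step 2: the map to the quotient.} Consider the variety
$$Y=\{(T,s_1,s_2,\eta_1,\eta_2)\mid T\in\sQ,\ \eta_k^2=R\,F(s_k)\}$$
and its $\mu_{12}$-cover $\tau^{12}=jR^3$. On the cover take $\theta=\tau^4/R$ and $\kappa=\tau^3/R$. The points
$$P_k=\bigl(\kappa^2M_k,\ \kappa^3(M_k+\nu)\bigr)$$
lie on the curve $y^2=x^3+x/3$, which we identify with $E(4)$. They define a point of the abelian surface $B'=\{P_1+P_2+P_3=0\}\subset E(4)^3$. Lemma \ref{syz} with $r=R$, followed by $(x,y)\mapsto(\tau^{-4}x,\tau^{-6}y)$, gives two points of the curve $y^2=x^3-1$, which we identify with $E(6)$.

Multiply $\tau$ by $\zeta=e^{2\pi i/12}$. On $E(6)$ the form $dx/y$ is multiplied by $\zeta^2$. On $E(4)$ it is multiplied by $-i$, and the $P_k$ are permuted cyclically. The eigenvalues on $B'$ are thus $-i\omega=\zeta$ and $-i\omega^2=\zeta^5$. We obtain a rational map
$$Y\dashrightarrow(B'\times E(6)^2)/\mu_{12}=X(1,2,2,5;12).$$

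Let $T_0=\diag(1,\omega,\omega^2)$ and $\sQ_0=\{T\in\sQ\mid\tr(T_0T)=0\}$. This is an irreducible divisor in $\sQ$. The group $SO_2$ fixing $v$ does not preserve it, so its translates are dense in $\sQ$. But $j,c_1,c_2,D$ are $SO_2$-invariant. Hence $jR\not\equiv0$ on $\sQ_0$, and the triples $(M_k)$ coming from $\PP(\sQ_0)$ are still dense in the plane. Since $M_1:M_2:M_3$ is the ratio of the $x$-coordinates of the $P_k$, the corresponding points are dense in $B'$. For fixed $T$, the two points of $E(6)$ vary independently. So the map remains dominant if $T$ runs through any family which dominates $\PP(\sQ_0)$.

{\it Step 3: the conic bundle.} Choose a non-zero polynomial $\ell(s)$ of degree at most $1$ over $\CC(\alpha)$ such that the matrix $T_1$ of the quartic $(s-\alpha)^3\ell(s)$ satisfies the linear condition $\tr(T_0T_1)=0$. The quartics $(s-\alpha)^4$ span the space of all quartics, so $\ell$ is not proportional to $s-\alpha$.

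The lines $T=\lambda T_0+T_1$ lie in $\PP(\sQ_0)$. Each has at most three points with $j=0$, so they move with $\alpha$ and sweep out this surface. It is therefore enough to parametrize the fourfold
$$\eta_k^2=R\,F(s_k),\qquad k=1,2,\qquad T=\lambda T_0+T_1.$$

Write $T=\left(\begin{smallmatrix}c&u^t\\u&T'\end{smallmatrix}\right)$ with $u\in\CC^2$. Using $j=\langle Tv,T^2v\rangle$, we find
$$j-c_1c_2=c\,\langle u,u\rangle+\langle u,T'u\rangle,\qquad D=\det(u,T'u).$$
As $T_0$ is diagonal, $u$ does not depend on $\lambda$. So $R$ has degree at most $1$ in $\lambda$, as have $F(s_1)$ and $F(s_2)$. These three polynomials are pairwise independent, because $R\ne0$ and the root of $F(s_k)$ moves with $s_k$. They satisfy a relation
$$q_0R+q_1F(s_1)+q_2F(s_2)=0,\qquad q_0,q_1,q_2\in\CC(\alpha,s_1,s_2)^*.$$
Over $\CC(\alpha,s_1,s_2)$, the map $(R:\eta_1:\eta_2)$ identifies our variety birationally with the smooth conic $q_0X_0^2+q_1X_1^2+q_2X_2^2=0$.

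Finally, let $r=R(T_1)\in\CC(\alpha)$ if this is non-zero, and $r=1$ otherwise. Make the base change $\ell(s_k)/(s_k-\alpha)=rz_k^2$, which expresses $s_k$ rationally in $\alpha,z_k$. At $\lambda=0$, each of $R,F(s_1),F(s_2)$ is now $r$ times a square, and the last two are non-zero. So the conic has a point over $\CC(\alpha,z_1,z_2)$, and it is rational over this field.
\end{proof}

This completes the proof of Proposition \ref{key}.

\section{Some remarks on the remaining cases}

Hypothesis $(*)$ was used only to exclude a factor $B_k$ on which $G$ acts through $\langle g_k\rangle$ with type $\frac1{12}(1,2,3,5)$. In that case $G$ acts trivially on $B_k/\langle g_k\rangle$, and $A/G$ dominates this fourfold. So the proof gives the following.

\begin{proposition}
Let $A$ and $G$ be as in Theorem \ref{main}, except that $(*)$ fails, and let $A/G$ be rationally connected. Then $A/G$ is unirational if and only if $X(1,2,3,5;12)$ is unirational. \qed
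\end{proposition}

Thus Question \ref{q1} is all that is left of the unirationality problem for cyclic quotients of products of elliptic curves. Step 2 of Lemma \ref{1225} realizes the type $\frac1{12}(1,5)$ on $E(4)^2$. This confirms that the abelian fourfold in question is isogenous to $E(4)^3\times E(6)$.

For Question \ref{q2}, one meets among the generic fibres the forms
$$y_k^2=x_k^3+c_kt,\qquad k=1,\dots,n,\qquad n=4,5,$$
with arbitrary non-zero $c_k$ in a function field. Theorem \ref{twisted} settles the case where the $c_k$ are squares. We do not know whether these forms are unirational in general.

\end{document}
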